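\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Eqn}{\mathrm{Eqn}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Plain}{\mathrm{Plain}}
\newcommand{\fl}[1]{\mathsf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\op}[1]{{\vdash_{#1}}}
\newcommand{\cl}[1]{{\dashv_{#1}}}
\newcommand{\dia}{{\Diamond}}
\newcommand{\tie}{{\bowtie}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\title{One Equation over a Finite Semigroup:\\ No Dichotomy and No Effective Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}
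\maketitle

\begin{abstract}
Solving systems of equations over a fixed finite semigroup is in P or NP-complete. For monoids, Larrauri, Mottet, and \v{Z}ivn\'y recently showed that a dichotomy persists when promises and arbitrary relations are added. We show that the dichotomy breaks down when the input is a single equation. If P${}\neq{}$NP, then there are finite aperiodic semigroups over which this problem is NP-intermediate, and they realize infinitely many degrees. Under the same assumption, no algorithm can tell from the multiplication table of a finite aperiodic monoid whether the problem is in P or NP-complete. If NP is not contained in subexponential time, then there is also a finite aperiodic monoid with an NP-intermediate problem.
\end{abstract}

\section{Introduction}

\paragraph*{Systems of Equations}
Fix a finite semigroup $S$. An equation over $S$ is an expression $u=v$, where $u$ and $v$ are words made of variables and elements of $S$. How does the difficulty of solving equations depend on $S$?

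For systems of equations the answer is known. Goldmann and Russell~\cite{GR02} proved that the problem is in P for commutative groups and NP-complete for all other finite groups. Kl\'ima, Tesson, and Th\'erien~\cite{KTT07} did the same for monoids, where the tractable cases are the regular commutative ones. Over any finite semigroup, solving systems is a finite-domain constraint satisfaction problem. By the theorem of Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20} it is therefore in P or NP-complete, and the borderline is given by a decidable algebraic condition. The classification for monoids has since been extended to promise problems by Larrauri and \v{Z}ivn\'y~\cite{LZ24}, and further to finitely generated promises with arbitrary extra relations by Larrauri, Mottet, and \v{Z}ivn\'y~\cite{LMZ25}. The latter paper is our starting point. We ask where this sequence of classifications has to stop.

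\paragraph*{Single Equations}
The other basic problem of the area, which we denote by $\Eqn(S)$, has just one equation as its input. It was studied for groups in~\cite{GR02}, and for monoids by Barrington, McKenzie, Moore, Tesson, and Th\'erien~\cite{BMMTT00}; see also~\cite{Tes03}. More than twenty-five years later it has not been classified. The theory of constraint satisfaction does not apply directly, since a conjunction of equations need not be expressible by one short equation.

There is evidence that $\Eqn(S)$ can be NP-intermediate, that is, neither in P nor NP-complete. For groups the problem is in P in the nilpotent case and NP-complete in the non-solvable case~\cite{GR02}. For solvable groups of Fitting length at least three it is not in P unless the Exponential Time Hypothesis fails~\cite{Wei20,IKK20,IKKW24}. It would be solvable in quasi-polynomial time for all solvable groups if conjunctions required large modular counting circuits (see~\cite{BMMTT00,Wei20}). This evidence thus rests on a quantitative hypothesis about satisfiability together with a long-standing conjecture in circuit complexity. It also depends on modular counting, so it says nothing about \emph{aperiodic} semigroups, those whose subgroups are all trivial.

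\paragraph*{Main Result}
We show that there is no dichotomy for single equations, assuming only P${}\neq{}$NP. No weaker assumption could suffice.

\begin{theorem}[Main theorem, informal version]\label{thm:informal}\mbox{}
\begin{enumerate}[label=(\arabic*),nosep]
\item If $\mathrm P\neq\mathrm{NP}$, then there is a finite aperiodic semigroup $S$ such that $\Eqn(S)$ is NP-intermediate.
\item If $\mathrm P\neq\mathrm{NP}$, then it is undecidable, given a finite aperiodic monoid $M$, whether $\Eqn(M)$ is in P, and also whether it is NP-complete.
\item If NP is not contained in subexponential time, then there is a finite aperiodic monoid $M$ such that $\Eqn(M)$ is NP-intermediate.
\end{enumerate}
\end{theorem}

We do not know whether P${}\neq{}$NP is enough in item~(3), and our construction says nothing about groups.

The idea is to make a finite semigroup enforce padding. We give finitely many rules for tables which force the number of rows to be superpolynomial in the number of columns, by a margin as small as we like. The left-hand side of a typical equation spells out such a table with its constants, and uses its variables to separate the columns. If a rule is broken, the equation has an easily found solution that points at the mistake. Otherwise, solving the equation amounts to satisfying a formula, but this formula has few variables compared with the length of the equation.

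The main obstacle is that the upper bound has to cover \emph{all} equations. A variable may take the value of any constant or product of constants. Moreover, by associativity, any factor of a word can be made one side of an equation. An equation could thus ask whether a partly unknown table can be filled in without a visible mistake, and questions of this kind are usually NP-hard. We avoid this by adding elements, called blanks, that match as few mistakes as possible. Blanks make the unintended equations easy, and they cannot be used to hide a mistake in an equation that encodes a formula.

\paragraph*{Other Related Work}
Padding and diagonalization of the kind we use go back to Ladner's theorem~\cite{Lad75}. Non-dichotomy results that build a computation into the instances are known for fragments of SNP~\cite{FV98} and for infinite-domain constraint satisfaction~\cite{BG08}. Describing the incorrect computations by a regular expression is a classical device~\cite{MS72}. Guessing a bounded number of positions in a word is also how the polynomial-time algorithms for certain aperiodic monoids in~\cite{BMMTT00,Tes03} work. The same works distinguish between equations with a constant right-hand side and equations with variables on both sides; we need the latter.

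Jamesson~\cite{Jam26} has extended the dichotomy for promise systems to further classes of algebras. Tractable single-equation problems over solvable groups are given in~\cite{FH20}. The companion problem of deciding whether an identity holds in a finite semigroup is studied, for example, in~\cite{AVG09,Kli09}; we do not consider it here.

\section{Background}\label{sec:background}

We write $\NN=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. The empty word is $\eps$. A \emph{factor} of a word is a block of consecutive letters.

\paragraph*{Semigroups and Languages}
A finite semigroup is \emph{aperiodic} if every element satisfies $a^k=a^{k+1}$ for some $k$. The monoid obtained from a semigroup $S$ by adjoining a new identity element is $S^1$. Two words $w,w'\in A^*$ are \emph{syntactically equivalent} for $L\subseteq A^*$ if $\alpha w\beta\in L\Leftrightarrow\alpha w'\beta\in L$ for all $\alpha,\beta\in A^*$. A language is \emph{star-free} if it can be built from finite languages by Boolean operations and concatenation. For instance, $B^*$ is star-free for each $B\subseteq A$. For a star-free language, syntactic equivalence is a congruence whose quotient is finite and aperiodic~\cite{Sch65}, and this quotient can be computed from an automaton for the language.

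\paragraph*{Equations}
An instance of $\Eqn(S)$ is a pair $u,v$ of non-empty words whose \emph{symbols} are variables and elements of $S$. Its \emph{length} is $N=|u|+|v|$. The question is whether some assignment of elements of $S$ to the variables gives $u$ and $v$ the same value. For finite $S$ this problem is in NP. We use $\ell$ for the length of an instance of 3SAT, and put $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$. Whenever we say that a problem is not NP-hard, this holds even for polynomial-time Turing reductions.

\paragraph*{Programs}
We use counter machines with a limited supply of tokens. A \emph{program} $\Pi$ has finitely many \emph{registers}, including $\fl{pool}$ and $\fl{out}$, and a finite set $Q$ of states, including $\fl{start}$, $\fl{halt}$, and $\fl{fail}$. Each state other than $\fl{halt}$ and $\fl{fail}$ has one \emph{instruction} $(\rho,\sigma,q_0,q_1)$, where $\rho\neq\sigma$ are registers and $q_0,q_1\in Q\setminus\{\fl{start}\}$. If $\rho$ is empty, the instruction jumps to $q_0$. Otherwise it moves one token from $\rho$ to $\sigma$ and jumps to $q_1$.

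On input $k\geq0$ the program begins in $\fl{start}$ with $k$ tokens in $\fl{pool}$ and no others. It \emph{fails} if it reaches $\fl{fail}$, and it \emph{halts} if it reaches $\fl{halt}$. In the second case its \emph{output} $j(k)$ is the number of tokens in $\fl{out}$. If $\Pi$ halts on all inputs, we put $j^*(n)=\max_{k\leq n}j(k)$.

\section{Non-Dichotomy and Undecidability}\label{sec:main}

Theorem~\ref{thm:informal} follows from the next statement, which involves no complexity assumption.

\begin{theorem}\label{thm:main}
From a program $\Pi$ one can compute a finite aperiodic semigroup $S$ such that the following hold for $S$ and the aperiodic monoid $M=S^1$.
\begin{enumerate}[label=(\arabic*)]
\item If $\Pi$ halts on every input, then 3SAT many-one reduces to both $\Eqn(S)$ and $\Eqn(M)$ in time $\ell^{O(1+j^*(\ell))}$.
\item Suppose that $\Pi$ halts on some input with output $j\geq1$. Then $\Eqn(M)$ is solvable in time $N^{O(N^{1/j})}$. Moreover, an equation over $S$ can be turned in polynomial time into a list of 3CNF formulas, each with $O(N^{1/j})$ variables, such that the equation is solvable if and only if one of the formulas is satisfiable.
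\item If $\Pi$ fails on some input, then $\Eqn(S)$ and $\Eqn(M)$ are in P.
\end{enumerate}
\end{theorem}

Sections~\ref{sec:tables} and~\ref{sec:monoid} contain the construction. Item~(1) is proved in Section~\ref{sec:hardness}, and items~(2) and~(3) in Section~\ref{sec:tractability}. To derive the consequences we need three routine facts, whose proofs are in Appendix~\ref{ap:programs}. Call $g\colon\NN\to\NN$ a \emph{rate} if it is computable, non-decreasing, and unbounded. Call a problem \emph{compressible} if, for every $\delta>0$, its instances of length $N$ can be decided in polynomial time using queries to 3SAT of length $O(N^\delta)$.

\begin{lemma}\label{le:programs}
(1) For every rate $g$ there is a program that halts on all inputs, has unbounded output, and satisfies $j^*\leq g$. (2) From a counter machine $\mathcal C$, started with all counters zero, one can compute a program that fails on some input if $\mathcal C$ terminates, and otherwise halts on all inputs with output $0$.
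\end{lemma}

\begin{lemma}\label{le:compress}
If a compressible problem is NP-hard, then $\mathrm P=\mathrm{NP}$.
\end{lemma}

\begin{lemma}\label{le:diagonal}
If $L$ is decidable and $\mathrm{3SAT}\notin\mathrm P^L$, then there is a rate $g$ such that 3SAT cannot be decided in time $\ell^{O(g(\ell))}$ with an oracle for $L$.
\end{lemma}

\begin{corollary}\label{cor:semigroups}
If $\mathrm P\neq\mathrm{NP}$, then there are finite aperiodic semigroups $S_1,S_2,\dots$ such that the problems $\Eqn(S_r)$ are NP-intermediate and pairwise inequivalent under polynomial-time Turing reductions.
\end{corollary}
\begin{proof}
After renaming variables and deleting repeated clauses, the formulas in Theorem~\ref{thm:main}(2) have length $O(N^{4/j})$. So $\Eqn(S)$ is compressible whenever $\Pi$ has unbounded output.

Suppose that $S_1,\dots,S_{r-1}$ have been obtained from such programs, and let $L$ be the disjoint union of their problems ($L=\emptyset$ if $r=1$). Then $L$ is compressible, so $\mathrm{3SAT}\notin\mathrm P^L$ by Lemma~\ref{le:compress}. Take $g$ from Lemma~\ref{le:diagonal}, a program for $g$ from Lemma~\ref{le:programs}(1), and let $S_r$ be its semigroup. By Theorem~\ref{thm:main}(1) and the choice of $g$, we have $\Eqn(S_r)\notin\mathrm P^L$. Hence $\Eqn(S_r)$ is neither in P nor equivalent to an earlier problem. Being compressible, it is not NP-hard.
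\end{proof}

\begin{corollary}\label{cor:undecidable}
From a counter machine $\mathcal C$ one can compute a finite aperiodic monoid $M$ such that $\Eqn(M)$ is in P if $\mathcal C$ terminates, and NP-complete otherwise. Hence, if $\mathrm P\neq\mathrm{NP}$, no algorithm separates the finite aperiodic monoids with $\Eqn(M)\in\mathrm P$ from those for which $\Eqn(M)$ is NP-complete.
\end{corollary}
\begin{proof}
Combine Lemma~\ref{le:programs}(2) with items~(3) and~(1) of Theorem~\ref{thm:main}. Termination of counter machines is undecidable~\cite{Min67}.
\end{proof}

\begin{corollary}\label{cor:monoid}
There is a finite aperiodic monoid $M$ such that $\Eqn(M)\in\mathrm{SUBEXP}$ and 3SAT reduces to $\Eqn(M)$ in time $\ell^{O(\log\ell)}$. In particular, $\Eqn(M)$ is NP-intermediate unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the program of Lemma~\ref{le:programs}(1) for $g(n)=1+\lfloor\log_2n\rfloor$. If $\Eqn(M)$ is NP-hard, then $\mathrm{NP}\subseteq\mathrm{SUBEXP}$. If it is in P, then NP even has quasi-polynomial-time algorithms.
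\end{proof}

\section{The Structure of Valid Tables}\label{sec:tables}

Fix a program $\Pi$ for the rest of the paper. In this section we define tables whose height is governed by the output of $\Pi$. A semigroup will be able to count, up to two, what lies between the occurrences of two variables. It will not be able to tell whether the two variables are neighbours. For this reason all rules speak about arbitrary intervals of columns.

\paragraph*{Tables}
From now on a \emph{state} is an element of $Q\cup\{\fl{turn},\fl{next},\fl{move}\}$. The set $F$ of \emph{flags} consists of the states, the registers, and five further symbols $\fl{todo}$, $\fl{centre}$, $\fl{cut}$, $\fl{on}$, and $\fl{low}$. A \emph{table} has $T\geq1$ rows and $n\geq2$ columns, and each cell holds a finite, possibly empty, multiset of flags. Intervals of columns are non-empty, and $I<J$ means that $I$ lies entirely to the left of $J$. For a flag $f$, a row $t$, and an interval $I$, let
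\[
f_t(I)=\min\bigl(2,\ \text{number of copies of $f$ in the cells of row $t$ within $I$}\bigr).
\]
Row $t$ \emph{is in} state $q$ if $q_t([n])\geq1$.

\paragraph*{The Standard Table}
The rules are modelled on one particular table, so we describe it first. Suppose that $\Pi$ halts on all inputs. Take a balanced binary search tree on $[n]$, and let $C_z$ be the set of nodes on the path from the root to $z$, so that $|C_z|\leq1+\log_2n$. The \emph{standard table} consists of one \emph{round} for each $z=1,\dots,n$. All rows of round $z$ have $\fl{centre}$ in column $z$, $\fl{todo}$ in the columns $z,\dots,n$, and $\fl{cut}$ in the columns of $C_z$.

Round $z$ consists of one \emph{stage} for each $X\subseteq C_z$. The sets $X$ are listed from $\emptyset$ to $C_z$ by counting in binary, with the leftmost element most significant. All rows of the stage have $\fl{on}$ in the columns of $X$. A stage has two parts.
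\begin{itemize}
\item First comes the run of $\Pi$ on input $|X|$, with one row for each configuration, in the state of that configuration. One token sits in each column of $X$ and is represented by the flag of its current register. An instruction that moves a token always picks the leftmost token of its register $\rho$. The last of these rows, which is in $\fl{halt}$, also has $\fl{low}$ in every column.
\item Then the register flags stay fixed and an odometer runs. Split $[n]$ into intervals, called \emph{wheels}, by starting a new one at each column with $\fl{out}$. To form the next row, find the rightmost wheel that contains $\fl{low}$, remove its leftmost $\fl{low}$, and put $\fl{low}$ in all columns of the wheels to its right. Stop when no $\fl{low}$ is left. These rows are in $\fl{turn}$, except for the last one, which is in $\fl{move}$ if $X=C_z$ and in $\fl{next}$ otherwise.
\end{itemize}
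The state of a row is written in each of its cells. In particular, no cell is empty.

\paragraph*{Rules}
A table is \emph{valid} if the following hold for all rows $s,t$ and all intervals $I,J,K$. Conditions that mention row $t+1$ are imposed only when $t<T$.
\begin{enumerate}[label=(R\arabic*),leftmargin=3.2em]
\item Every row is in exactly one state, and this state is not $\fl{fail}$. Row $1$ is in $\fl{start}$ and row $T$ is in $\fl{move}$. If row $t$ is in $\fl{next}$ or $\fl{move}$, then row $t+1$ is in $\fl{start}$. If row $t$ is in $\fl{halt}$ or $\fl{turn}$, then row $t+1$ is in $\fl{turn}$, $\fl{next}$, or $\fl{move}$.
\item We have $\fl{cut}_{t+1}(I)=\fl{cut}_t(I)$ unless row $t$ is in $\fl{move}$, and $\fl{on}_{t+1}(I)=\fl{on}_t(I)$ unless it is in $\fl{next}$ or $\fl{move}$. If it is in $\fl{halt}$ or $\fl{turn}$, then $\fl{out}_{t+1}(I)=\fl{out}_t(I)$.
\item We have $\fl{todo}_1(I)\geq1$. If $\fl{todo}_t(I)\geq1$ and $\fl{centre}_t(I)=0$, then $t<T$ and $\fl{todo}_{t+1}(I)\geq1$.
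\item If $I<J$ are adjacent, $\fl{centre}_s(I)\geq1$, and $\fl{centre}_t(J)\geq1$, then $\fl{cut}_s(J)\geq1$ or $\fl{cut}_t(I)\geq1$.
\item We have $\fl{on}_1([n])=0$. If row $t$ is in $\fl{move}$, then $\fl{cut}_t(I)\geq1$ implies $\fl{on}_t(I)\geq1$. In that case also $\fl{on}_{t+1}([n])=0$.
\item Let row $t$ be in $\fl{next}$, with $\fl{cut}_t(J)\geq1$ and $\fl{on}_t(J)=0$. Then $\fl{on}_{t+1}(I)=\fl{on}_t(I)$ for $I<J$, and $\fl{on}_{t+1}(J)\leq1$. If $\fl{on}_{t+1}(J)=1$, then $\fl{on}_{t+1}(K)=0$ for $J<K$.
\item If row $t$ is in $\fl{start}$, then $\fl{pool}_t(I)=\fl{on}_t(I)$, and $\tau_t(I)=0$ for all other registers $\tau$.
\item Let row $t$ be in a state with instruction $(\rho,\sigma,q_0,q_1)$. Then row $t+1$ is in $q_0$ if $\rho_t([n])=0$, and in $q_1$ otherwise. Suppose also that row $t$ has at most one register flag within $I$. If $\rho_t(I)=1$ and row $t$ has no $\rho$ to the left of $I$, then the only register flag of row $t+1$ within $I$ is a single $\sigma$. Otherwise $\tau_{t+1}(I)=\tau_t(I)$ for all registers $\tau$.
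\item If row $t$ is in $\fl{halt}$, then $\fl{low}_t(I)\geq1$. If it is in $\fl{next}$ or $\fl{move}$, then $\fl{low}_t([n])=0$.
\item Let row $t$ be in $\fl{halt}$ or $\fl{turn}$, and call $I$ \emph{cleared} if $\fl{low}_t(I)\geq1$ and $\fl{low}_{t+1}(I)=0$. No two disjoint intervals are both cleared. If $I$ is cleared, $I<J<K$, and $\fl{out}_t(J)\geq1$, then $\fl{low}_t(K)=0$ and $\fl{low}_{t+1}(K)\geq1$.
\end{enumerate}

\begin{lemma}\label{le:standard}
If $\Pi$ halts on all inputs, then the standard table with $n$ columns is valid and can be constructed in time $n^{O(1+j^*(n))}$.
\end{lemma}
\begin{proof}
Only (R4), (R6), and (R10) are not immediate from the description. For (R4), let $a\in I$ and $b\in J$ be the two centres. Their lowest common ancestor lies in $C_a\cap C_b$ and between $a$ and $b$, hence in $I$ or in $J$. For (R6), a binary increment adds the rightmost element $p$ of $C_z\setminus X$ to $X$ and removes everything to the right of $p$. Since $J$ meets $C_z\setminus X$, either $p\in J$ or $p$ is to the right of $J$, and the rule holds in both cases. For (R10), exactly one column loses its $\fl{low}$ in each step, and every cleared interval contains this column. An $\fl{out}$ in $J$ starts a later wheel, so $K$ lies within the wheels that are reset.

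There are $n$ rounds, each with at most $2n$ stages. A halting run repeats no configuration, so it has at most $|Q|(n+1)^r$ rows, where $r$ is the number of registers. There are at most $1+j^*(n)$ wheels, so the odometer takes at most $(n+1)^{1+j^*(n)}$ steps.
\end{proof}

A valid table can look quite different from the standard one. A cell may contain many tokens, and then the rules do not force $\Pi$ to be simulated correctly. The purpose of the rounds and stages is to guarantee that at least one simulation is correct.

\begin{proposition}\label{prop:lower}
Let $k\geq0$, and suppose that there is a valid table with $T$ rows and $n\geq4^k$ columns. Then $\Pi$ halts on input $k$, and $T\geq(n/4^k)^{j(k)}$.
\end{proposition}
\begin{proof}
Put $b=\lfloor n/4^k\rfloor\geq1$.

\emph{A row with many cuts.} By (R3), for every column $a$ there is a row $t(a)$ with $\fl{centre}$ in column $a$. Start with an interval of $4^kb$ columns and split it into halves $I<J$. By (R4), either $\fl{cut}_{t(a)}(J)\geq1$ for all $a\in I$, or $\fl{cut}_{t(a)}(I)\geq1$ for all $a\in J$. In the first case set $J$ aside and continue with $I$. In the second case do the opposite. After $2k$ steps, pick a column $a$ in the remaining interval. Row $t(a)$ has a $\fl{cut}$ in each of the $2k$ intervals that were set aside. They are disjoint and each has at least $b$ columns. Name them $J_1<K_1<\dots<J_k<K_k$.

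\emph{A row with exactly $k$ tokens.} Cut the table after every row in $\fl{move}$, and consider the piece that contains row $t(a)$. By (R2), all rows of this piece have a $\fl{cut}$ in every $J_i$. We claim that for $i=0,\dots,k$ the piece contains a row in $\fl{start}$ that has exactly one $\fl{on}$ in each of $J_1,\dots,J_i$ and no other $\fl{on}$.

For $i=0$ take the first row of the piece, using (R1) and (R5). Given such a row for $i-1$, let $t+1$ be the first later row with an $\fl{on}$ in $J_i$. It exists and belongs to the piece by (R5). Up to and including row $t+1$, the $\fl{on}$ counts to the left of $J_i$ do not change, by (R2) and by (R6) with $J=J_i$. By (R2), row $t$ is in $\fl{next}$. Hence row $t+1$ is in $\fl{start}$, and by (R6) it has exactly one $\fl{on}$ in $J_i$ and none further right. This proves the claim.

\emph{The run.} Take the row given by the claim for $i=k$. By (R7), it has one $\fl{pool}$ in each $J_i$ and no other register flags. Apply (R8) to single columns. By induction, the following rows carry out the run of $\Pi$ on input $k$, with every token staying in its column. By (R1) this run cannot fail or be cut short by the end of the table. So it reaches a row in $\fl{halt}$, in which exactly $j=j(k)$ of the intervals $J_i$ contain an $\fl{out}$.

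\emph{The odometer.} For each of these $J_i$, choose $b$ consecutive columns of $K_i$. This gives intervals $H_1<\dots<H_j$. Consider the rows from the row in $\fl{halt}$ up to the first later row in $\fl{next}$ or $\fl{move}$. By (R1) and (R2), in all these rows there is an $\fl{out}$ between any two of the $H_i$. Define the \emph{rank} of such a row as
\[
\sum_{i=1}^j a_i(b+1)^{j-i},
\]
where $a_i$ is the number of columns of $H_i$ without $\fl{low}$. By (R9), the rank starts at $0$ and ends at $(b+1)^j-1$.

In a step that clears no column of any $H_i$, the rank does not increase. In any other step, (R10) shows that exactly one column is cleared, say in $H_i$. Then $a_i$ grows by at most one and $a_1,\dots,a_{i-1}$ do not grow. Again by (R10), each of $a_{i+1},\dots,a_j$ drops from $b$ to $0$. So the rank increases by at most one in every step, and $T\geq(b+1)^j\geq(n/4^k)^j$.
\end{proof}

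\paragraph*{Views}
Take rows $s\leq t$ of a table and a partition of $[n]$ into intervals $I_1<\dots<I_e$, where $2\leq e\leq7$. The corresponding \emph{view} records $e$, the number $\min(t-s,2)$, whether $s=1$, whether $t=T$, and all the counts $f_s(I_i)$ and $f_t(I_i)$. There are finitely many possible records of this form. A view determines the counts on every interval that is a union of its parts. Call a view \emph{bad} if these counts exhibit a violation of a rule. A violation involves at most two rows and at most three intervals, besides the whole row and the columns to the left of one of the intervals. Three intervals cut $[n]$ into at most seven parts. This gives the following.

\begin{observation}\label{obs:views}
A table is valid if and only if none of its views is bad. The set of bad views can be computed from $\Pi$.
\end{observation}

\section{The Monoid}\label{sec:monoid}

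We define two languages $L_1$ and $L_2$ over overlapping alphabets, and then a monoid in which their words, once enclosed in markers, all have the same value.

\paragraph*{Letters}
The \emph{shared} letters are the elements of $V=\{0,1\}\times\{0,\dots,6\}$. The two components are the \emph{bit} and the \emph{mark}. A shared letter is \emph{marked} if its mark is non-zero, and $V_i$ is the set of letters with mark $i$. The two unmarked shared letters are written $0$ and $1$. All other letters introduced below are \emph{private}. Put
\[
\Gamma=V\cup F\cup\{\#,\dia,\Box_1\},\qquad
A_1=\Gamma\cup\{\langle B\rangle\mid B\subseteq\Gamma\},\qquad
A_2=V\cup\{\tie,\Box_2\}.
\]
The letters $\langle B\rangle$ are the \emph{blanks}. A word over $A_1$ is \emph{clean} if it contains neither blanks nor marked letters. For $B\subseteq\Gamma$ let
\[
\widehat B=B\cup\{\langle B'\rangle\mid B'\subseteq B\}.
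\]
Note that $\widehat\Gamma=A_1$ and that $B\mapsto\widehat B$ commutes with intersections.

\paragraph*{Patterns}
Let $B\subseteq\Gamma$ and let $\mu$ be a finite multiset of flags. The \emph{zone} $Z(B,\mu)$ is the set of words from which one can delete letters forming the multiset $\mu$ so that what remains is in $\widehat B^*$. We call $B$ the \emph{permitted set} of the zone. A \emph{pattern} is a product $Z_0D_1Z_1\cdots D_rZ_r$, where each $Z_i$ is a zone and each $D_i$ is one of $\{\#\},V_1,\dots,V_6$. A \emph{match} of a word is a factorization according to a pattern, together with a choice of the deleted letters in each zone. The deleted letters and the letters that correspond to the $D_i$ are the \emph{anchors} of the match. A blank is never an anchor.

We use the zones $A_1^*=Z(\Gamma,\emptyset)$ and $\Plain=Z(\{0,1,\dia,\Box_1\}\cup F,\emptyset)$. In addition, for $\gamma\colon F\to\{0,1,2\}$ and $i\in[7]$, we use the zone $Z_i(\gamma)$. Its multiset has $\gamma(f)$ copies of each flag $f$. Its permitted set consists of $\dia$, $\Box_1$, the flags with $\gamma(f)=2$, and the shared letters with mark less than $i$. Thus a word over $\Gamma$ lies in $Z_i(\gamma)$ if and only if it has no $\#$, it has no mark $i$ or larger, and its flag counts truncated at two are given by $\gamma$. For $2\leq e\leq7$ put
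\[
\Row(\gamma_1,\dots,\gamma_e)=Z_1(\gamma_1)\,V_1\,Z_2(\gamma_2)\,V_2\cdots V_{e-1}\,Z_e(\gamma_e).
\]
In a match of this pattern, the anchor from $V_i$ is the first letter with mark $i$.

\paragraph*{Two Languages}
The letters $\#$ split a word $w\in A_1^*$ into possibly empty factors, which we call its \emph{rows}. Let $\Err$ consist of the words that satisfy at least one of the following conditions.
\begin{enumerate}[label=(E\arabic*),leftmargin=3.2em]
\item Some row contains a letter of $V_1$, and some row lies in $\Plain$.
\item Some row lies in $\Plain\,V_1A_1^*$, and some row lies in $\Plain\,V_2A_1^*$.
\item There are a bad view, with counts $\gamma_1,\dots,\gamma_e$ and $\gamma'_1,\dots,\gamma'_e$ for its two rows, and rows $s\leq t$ of $w$ that lie in $\Row(\gamma_1,\dots,\gamma_e)$ and $\Row(\gamma'_1,\dots,\gamma'_e)$ respectively. Moreover, the view correctly records $\min(t-s,2)$, whether $s$ is the first row, and whether $t$ is the last.
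\end{enumerate}
Let $\Sat$ be the set of clean words with no factor $\dia a\dia b\dia c\dia$ where $a,b,c\in\{\eps,0\}$. Put $L_1=\Err\cup\Sat$. Every word in $\Err$ has a marked letter, so this union is disjoint. Let $L_2$ be the set of words over $A_2$ with no factor $a\tie b$ where $a$ and $b$ are shared letters with bit $1$. We refer to the factors excluded in $\Sat$ and in $L_2$ as \emph{forbidden}. They have length at most seven.

The \emph{profile} of a clean word records its number of letters $\#$, its flag counts before the first $\#$, and its flag counts after the last $\#$, all truncated at two. If there is no $\#$, the flags are counted in the whole word.

\begin{lemma}\label{le:err}
(1) $\Err$ is a finite union of patterns, all of whose zones permit $0$ and $\Box_1$. (2) Clean words with the same profile are syntactically equivalent for $\Err$.
\end{lemma}
\begin{proof}
(1) Each condition describes one or two rows by patterns. For each possible order of these rows, write $\#$ or $\#A_1^*\#$ between them, nothing or $A_1^*\#$ before them, and nothing or $\#A_1^*$ after them. In (E3) the view dictates these choices.

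(2) Replace a clean factor of a word by a clean word with the same profile. This amounts to two kinds of change. First, a clean factor of a row is replaced by one with the same truncated flag counts. In each of the row patterns in (E1)--(E3), a non-empty factor of this kind lies inside a single zone, an empty one can be assigned to a zone, and membership in that zone is unaffected. Second, a non-empty block of clean rows is replaced by another such block. This does not affect whether some row lies in $\Plain$. All other rows mentioned in (E1)--(E3) contain marked letters, so they are outside the block, and it does not change which of them are first, last, or consecutive.
\end{proof}

We fix the union of patterns from part~(1). All matches below refer to it, so they have a bounded number of anchors.

\paragraph*{The Congruence}
For $w,w'\in A_i^*$, write $w\approx_iw'$ if both of the following hold.
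\begin{itemize}
\item Either $w=w'$, or both words have length at least six and agree in their first six and in their last six letters.
\item If $i=1$, the words are syntactically equivalent for $\Err$ and for $\Sat$, and both or neither are clean. If $i=2$, they are syntactically equivalent for $L_2$.
\end{itemize}
Let $\Omega$ consist of $A_1\cup A_2$ together with two \emph{opening markers} $\op1,\op2$ and two \emph{closing markers} $\cl1,\cl2$. A word over $\Omega$ is \emph{legal} if it has no two adjacent shared letters and has the form $\alpha w\beta$ with
\[
\alpha\in\{\eps,\op i\},\qquad w\in A_i^*,\qquad\beta\in\{\eps,\cl i\}
\]
for some $i\in\{1,2\}$. We call $i$ its \emph{type} and $w$ its \emph{body}. Only the words in $V\cup\{\eps\}$ have both types.

For $W\in\Omega^*$, let $W^\circ$ be the prefix of $W$ that ends with its first closing marker, or $W$ itself if there is none. We call $W$
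\begin{itemize}[nosep]
\item \emph{accepted} if $W^\circ$ is a legal word $\op i\,w\,\cl i$ with $w\in L_i$;
\item \emph{pending} if $W^\circ$ is legal and lacks an opening or a closing marker;
\item \emph{rejected} otherwise.
\end{itemize}
The type, markers, and body of an accepted or pending word are those of $W^\circ$. Define an equivalence $\sim$ on $\Omega^*$ as follows. All accepted words form one class. The rejected words form two classes, according to whether they begin with $\op1$. Two pending words are equivalent if they have a common type $i$, the same markers, and $\approx_i$-equivalent bodies.

\begin{lemma}\label{le:monoid}
The relation $\sim$ is a congruence in which $\eps$ is alone in its class. The monoid $M=\Omega^*/{\sim}$ is finite and aperiodic, and can be computed from $\Pi$.
\end{lemma}

The proof is a direct verification, given in Appendix~\ref{ap:monoid}. We put $S=\Omega^+/{\sim}$, so that $M=S^1$.

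It is convenient to work with words instead of classes. Fix a shortest representative of each element of $M$. It has length less than $|M|$. We read the constants of an equation as these representatives. An assignment $h$ sends variables to words in $\Omega^*$ when we work over $M$, and to words in $\Omega^+$ when we work over $S$. It is a solution of $u=v$ if $h(u)\sim h(v)$.

\section{Hardness}\label{sec:hardness}

We now prove item~(1) of Theorem~\ref{thm:main}, so assume that $\Pi$ halts on every input.

Let $\varphi$ be a formula with three literals in each clause, repetitions allowed, over propositional variables $p_1,\dots,p_r$. Put $m=2r$. The equation has variables $x_1,\dots,x_m$, where $x_{2i-1}$ stands for $p_i$ and $x_{2i}$ for its negation. Take the standard table with $m+1$ columns, and let $c_{t,i}$ be a word that lists the flags in row $t$ and column $i$. These words are non-empty. Put
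\[
R_t=c_{t,1}\,x_1\,c_{t,2}\,x_2\cdots x_m\,c_{t,m+1}.
\]
Let $C$ be the product of the words $\Box_1\dia x\dia y\dia z\dia$ over all clauses, where $x,y,z$ stand for the literals of the clause. The equation is $u=v$ with
\[
u=\op1\,R_1\#R_2\#\cdots\#R_T\,C\,\cl1,\qquad
v=\op2\,x_1\tie x_2\,\Box_2\,x_3\tie x_4\,\Box_2\cdots x_{m-1}\tie x_m\,\cl2.
\]
We may assume that the encoding of $\varphi$ has length $\ell\geq m+1$. By Lemma~\ref{le:standard}, the equation can then be written down in time $\ell^{O(1+j^*(\ell))}$.

\begin{proposition}\label{prop:hardness}
If $\varphi$ is satisfiable, then $u=v$ has a solution over $S$. If $u=v$ has a solution over $M$, then $\varphi$ is satisfiable.
\end{proposition}
\begin{proof}
Given a satisfying assignment, send each $x_i$ to the letter $0$ or $1$ according to the value of its literal. Both sides become legal, with bodies in $\Sat$ and $L_2$ respectively. So both are accepted.

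Conversely, let $h$ be a solution over $M$. Since $h(u)$ begins with $\op1$ and $h(v)$ begins with $\op2$, they can be equivalent only by both being accepted, with types $1$ and $2$.

Suppose that some $h(x_i)$ contains a private letter. Take the least such $i$, and the first private letter $a$ of $h(x_i)$. On both sides the variables first appear in the order $x_1,\dots,x_m$. So on neither side is this occurrence of $a$ preceded by a closing marker, and $a$ occurs in both $h(u)^\circ$ and $h(v)^\circ$. But no private letter occurs in legal words of both types. Hence all values consist of shared letters, and by legality they lie in $V\cup\{\eps\}$.

Let $w$ be the body of $h(u)$. Its rows are $h(R_1),\dots,h(R_{T-1})$ and $h(R_TC)$. Each of them contains all the variables, first appearing in the same order, so (E1) and (E2) fail. Suppose that (E3) holds for rows $s,t$ and a bad view with $e$ parts. For $i<e$, the anchor from $V_i$ comes in both rows from the first occurrence of the same variable, namely the variable $x_{a_i}$ of least index whose value has mark $i$. Thus $a_1<\dots<a_{e-1}$. Cut the columns after $a_1,\dots,a_{e-1}$. Since $C$ contains no flags, the bad view is the view of the standard table for this partition and the rows $s,t$. This contradicts Lemma~\ref{le:standard} and Observation~\ref{obs:views}.

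So $w\notin\Err$, and therefore $w\in\Sat$. All values lie in $\{\eps,0,1\}$, and every clause has a literal whose variable has value $1$. Since the body of $h(v)$ is in $L_2$, no two complementary literals both have value $1$. Making these literals true satisfies $\varphi$.
\end{proof}

\section{Tractability}\label{sec:tractability}

We now consider an arbitrary equation $u=v$ of length $N$. Unless stated otherwise, everything in this section applies both over $S$ and over $M$. Call a solution $h$ \emph{critical} if $h(u)$ and $h(v)$ are accepted with different types, and the body of type $1$ lies in $\Sat$. We show that if any other solution exists, then a solution is easy to find. If not, only few variables matter.

\paragraph*{Simple Assignments}
An assignment is \emph{$c$-simple} if the sequence of the $N$ symbols of the equation can be cut into at most $c$ intervals so that any two variables that occur in exactly the same intervals have the same value. For fixed $c$, there are $O(N^c)$ such assignments with values in $M$, and they can be listed in polynomial time.

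\begin{proposition}\label{prop:simple}
There is a constant $c$, depending only on $\Pi$, such that every equation with a non-critical solution has a $c$-simple solution.
\end{proposition}
\begin{proof}
Let $h$ be a non-critical solution. We modify it by the following scheme. First we \emph{pin} a bounded number of letter positions in $h(u)$ and $h(v)$. A symbol of the equation is pinned if it produces a pinned letter. The maximal intervals of unpinned symbols in $u$ and in $v$ are the \emph{gaps}. A variable is \emph{frozen} if it has a pinned occurrence, or if it occurs in a gap that $h$ sends to $\eps$. Frozen variables keep their values. Every other variable is \emph{free}, and receives a \emph{default} value that depends only on the set of gaps in which it occurs.

The pinned symbols and the gaps witness that the new assignment is $c$-simple for a constant $c$. The following properties will be used throughout.
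\begin{enumerate}[label=(\alph*),nosep]
\item Pinned letters survive in the same order. Adjacent pinned letters remain adjacent. A pinned first or last letter remains first or last, and an empty side remains empty.
\item If the defaults are single letters, then every factor of a new word that avoids the inserted letters was already present at the corresponding place of the old word.
\end{enumerate}
It remains to choose pins and defaults so that both sides stay in their common class.

\medskip\noindent\textbf{Both sides are rejected.}
Pin their first letters and use the default $00$. Consider a side that contains a free variable, and let $P$ be the word produced by the symbols before the first free occurrence. If $P$ contains a closing marker, then the prefix up to the first closing marker is unchanged. Otherwise the new prefix contains $00$ and is illegal. In both cases the side is still rejected, and it has the same first letter.

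\medskip
In the remaining cases we pin the markers of $h(u)^\circ$ and $h(v)^\circ$, and no default contains a marker. So the markers keep their roles. Every occurrence of a free variable lies inside a body or after a closing marker, where it is irrelevant.

\medskip\noindent\textbf{Both sides are pending.}
They have a common type $i$ and $\approx_i$-equivalent bodies. Pin the first six and the last six letters of each body, or all of them if there are fewer. The defaults will be private letters of $A_i$. Hence legality is preserved, and so is the first condition in the definition of $\approx_i$. Since forbidden factors have length at most seven, the syntactic class for $L_2$ is then determined by whether the body has a forbidden factor. The same holds for $\Sat$ if the body is clean. There are three subcases, and both bodies fall under the same one.

\emph{Type $2$.} In each body pin one forbidden factor, if there is one, and use the default $\Box_2$. By~(a) a pinned factor survives, and by~(b) no forbidden factor is created.

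\emph{Type $1$, clean bodies.} Again pin one forbidden factor in each body, if there is one. Also pin the first and the last $\#$, and two copies of each flag (or as many as there are) in each part of the body that the profile counts. Use the default $\Box_1$. The bodies stay clean and keep their class for $\Sat$. They also keep their profile, because no flag or $\#$ is inserted. By Lemma~\ref{le:err}(2) they keep their class for $\Err$.

\emph{Type $1$, bodies that are not clean.} Pin a blank or a marked letter in each body. Then the bodies do not become clean, and all words that are not clean are syntactically equivalent for $\Sat$. It remains to treat $\Err$. Fix a finite set of representatives of the $\approx_1$-classes. The class of a body $w$ for $\Err$ is determined by the pairs $(\alpha,\beta)$ of representatives with $\alpha w\beta\in\Err$. For each of the two bodies and each such pair, choose a match of $\alpha w\beta$ and pin those of its anchors that lie in $w$.

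A gap inside a body with non-empty value now lies within a single zone of every match chosen for this body, and it contains no anchor. For a free variable $x$, let $B_x$ be the intersection of the permitted sets of all zones, in all chosen matches, that contain a gap in which $x$ occurs. If there are no such zones, put $B_x=\Gamma$. The default for $x$ is the blank $\langle B_x\rangle$. All chosen matches survive this replacement.

Conversely, take any match of $\alpha w'\beta$, where $w'$ is a new body. An inserted blank $\langle B_x\rangle$ is not an anchor, so it lies in a zone whose permitted set contains $B_x$. The old value $h(x)$ is a word over $\widehat{B_x}$, because its letters lay in $\widehat B$ for each of the sets $B$ that were intersected. Putting the old values back therefore gives a match of $\alpha w\beta$. So the class for $\Err$ is unchanged.

\medskip\noindent\textbf{Both sides are accepted.}
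In each body that lies in $\Err$, pin the anchors of one match. If both sides have the same type $i$, use the default $\Box_i$. This preserves legality. It preserves membership in $\Sat$ and in $L_2$ by~(b), and membership in $\Err$ because every zone permits $\Box_1$.

Now suppose that the types differ. As $h$ is not critical, the body of type $1$ lies in $\Err$. First treat the free variables that do not occur in both bodies. Use $\Box_2$ for those that occur in the body of type $2$, and $\Box_1$ for the others. As before, both sides remain accepted. A free variable that occurs in both bodies has its value in $V\cup\{\eps\}$, by legality. Over $S$ this value is a shared letter, and we replace it by $0$. This preserves legality and $L_2$, and every zone permits $0$. Over $M$ we replace it by $\eps$. This deletes no anchor, so the match survives. In a legal word the neighbours of a shared letter are private. Hence the deletions create neither adjacent shared letters nor a factor $a\tie b$ with $a,b$ shared, and both sides remain accepted.
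\end{proof}

\paragraph*{Critical Solutions}
If there are no other solutions, then a critical solution reveals a valid table inside the equation.

\begin{proposition}\label{prop:table}
Suppose that all solutions of $u=v$ are critical. Let $h$ be a solution whose values are the fixed representatives, and let $X$ be the set of variables that have value $0$ or $1$ and occur in the body of type $1$. If $X\neq\emptyset$, then there is a valid table with $|X|+1$ columns and at most $|M|N$ rows.
\end{proposition}
\begin{proof}
Let $w$ be the body of type $1$. It is clean and has at most $|M|N$ rows. Suppose that we give marks to some variables in $X$, keeping their bits. Legality is unaffected, and the other body stays in $L_2$. If this turned $w$ into a word of $\Err$, we would have a non-critical solution. So no marking does.

Give mark $1$ to a single $x\in X$. Since (E1) fails, $x$ occurs in every row of $w$. Next give marks $1$ and $2$ to two variables of $X$. Since (E2) fails, their first occurrences come in the same order in every row. So we can write $X=\{x_1,\dots,x_m\}$ in such a way that in every row the first occurrences appear in this order. They cut each row into $m+1$ pieces. Define a table by letting each cell hold the flags of the corresponding piece.

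Suppose that this table has a bad view, for rows $s\leq t$ and the partition that cuts after the columns $a_1<\dots<a_{e-1}$. Give mark $i$ to $x_{a_i}$ for each $i<e$. In any row, the first occurrences of these variables delimit $e$ stretches. The $i$th stretch contains only marks less than $i$, and it contains exactly the flags of the $i$th part of the partition. So rows $s$ and $t$ witness (E3), which is impossible. By Observation~\ref{obs:views}, the table is valid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and (3)]
If $\Pi$ halts on input $k$ with output $j\geq1$, put $m_0=\lceil4^k(|M|N)^{1/j}\rceil$. If $\Pi$ fails on input $k$, put $m_0=4^k$. In either case, Proposition~\ref{prop:lower} shows that a valid table with at most $|M|N$ rows has at most $m_0$ columns.

The algorithm first tries all $c$-simple assignments, and accepts if one of them is a solution. Suppose that none is. By Proposition~\ref{prop:simple}, all solutions are then critical.

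Consider a solution $h$ whose values are the fixed representatives. We try both orientations of the equation, so we may assume that $h(u)$ has type $1$. We guess the at most four symbols that produce the markers of $h(u)^\circ$ and $h(v)^\circ$, and the values of the variables among them. There are $O(N^4)$ guesses. A variable that occurs before the symbol producing the opening marker of its side must have value $\eps$. (Over $S$ there is no such variable.) Call any remaining variable \emph{inner} to a side if it occurs strictly between the guessed symbols of that side.

Give the value $\Box_1$ to the remaining variables that are not inner to $v$, and $\Box_2$ to those that are inner to $v$ only. This preserves legality and cleanliness and creates no forbidden factor, so we still have a critical solution. Let $Y$ be the set of variables that are inner to both sides. Their values are in $\{\eps,0,1\}$, and by Proposition~\ref{prop:table} at most $m_0$ of these values are non-empty. The guess determines $Y$ and the values of all other variables.

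It therefore suffices to try at most $(2N+1)^{m_0}$ assignments for each guess. This takes polynomial time if $\Pi$ fails on some input, which proves item~(3). In the situation of item~(2) it takes time $N^{O(N^{1/j})}$.

Finally, over $S$ no value is empty, so we may discard all guesses with $|Y|>m_0$. For each remaining guess, let the variables of $Y$ range over $\{0,1\}$. We check that the two sides, up to their first closing markers, are legal words $\op1\,w\,\cl1$ and $\op2\,w'\,\cl2$ with $w$ clean. This does not depend on the values in $Y$, and we discard the guess if the check fails. Otherwise the assignment is a solution exactly when $w$ and $w'$ have no forbidden factor. Each place where such a factor could occur gives a clause with at most three literals over $Y$. We add the conjunction of these clauses to the list. If a $c$-simple solution was found at the start, we output a fixed satisfiable formula instead. This completes the proof of item~(2).
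\end{proof}

\appendix

\section{Auxiliary Results About the Monoid}\label{ap:monoid}

\begin{proof}[Proof of Lemma~\ref{le:monoid}]
A zone is a finite union of languages $\widehat B^*f_1\widehat B^*\cdots f_r\widehat B^*$, so it is star-free. Hence $\Err$ is star-free by Lemma~\ref{le:err}(1), and so are $\Sat$, $L_2$, and the set of clean words. Agreement in the first and last six letters also defines a congruence with a finite aperiodic quotient. So $\approx_i$ is a congruence, $A_i^*/{\approx_i}$ is finite and aperiodic, and $L_i$ is a union of its classes. Each word in $V\cup\{\eps\}$ is alone in its $\approx_i$-class. It follows that $\sim$ is an equivalence of finite index in which these words are alone in their classes.

Let $W\sim W'$ be distinct, and let $a\in\Omega$. We show that $Wa\sim W'a$ and $aW\sim aW'$. If $a$ is a closing marker, then $(aW)^\circ=(aW')^\circ=a$, so $aW\sim aW'$. For left multiplication we may thus assume that $a$ is not a closing marker, so that $(aW)^\circ=aW^\circ$, and likewise for $W'$.

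Suppose that $W$ and $W'$ are accepted or rejected. Appending $a$ changes neither this status nor the first letter. Each of $W^\circ$ and $W'^\circ$ is illegal or begins with an opening marker. So $aW$ and $aW'$ are rejected, with the same first letter.

Suppose that they are pending. They have the same unique type $i$ and the same markers. Also, $W^\circ$ and $W'^\circ$ have the same first letter and the same last letter. If they have a closing marker, appending $a$ changes nothing. In every other case of multiplication by $a$, on either side, these data determine whether the prefix up to the first closing marker is legal. If it is illegal, both products are rejected with the same first letter. If it is legal, both have type $i$, the same markers, and $\approx_i$-equivalent bodies. They are then equivalent, whether accepted, pending, or rejected. So $\sim$ is a congruence.

For aperiodicity, let $W\in\Omega^+$. If $W$ contains a closing marker, all its positive powers are equivalent. If it does not, and some power is illegal, then all higher powers are rejected with the same first letter. Otherwise $W\in A_i^*$ for some $i$, all its powers are pending, and $W^k\approx_iW^{k+1}$ for large $k$.

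Finally, $\sim$ is decidable uniformly in $\Pi$, by Observation~\ref{obs:views}. So the multiplication table can be computed by extending representatives one letter at a time until no new class appears.
\end{proof}

\section{Programs and Diagonalization}\label{ap:programs}

\begin{proof}[Proof of Lemma~\ref{le:programs}]
A counter machine has instructions that increment a counter, and instructions that decrement a counter if it is non-zero and jump otherwise. Such machines compute all computable functions~\cite{Min67}. A program simulates a counter machine with one register per counter. An increment takes a token from $\fl{pool}$, and jumps to $\fl{halt}$ if there is none. A decrement returns a token to $\fl{pool}$. We duplicate the initial state so that it is never re-entered.

For~(1), simulate a machine that does the following for $i=1,2,\dots$: it computes in some counter the least $n_i$ with $g(n_i)\geq i$, and then increments $\fl{out}$. Since $\fl{out}$ grows without bound, the program halts on every input, and its output is unbounded. If the output on input $k$ is $i\geq1$, then some register held $n_i$ tokens. So $k\geq n_i$ and $i\leq g(k)$. As $g$ is non-decreasing, $j^*\leq g$.

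For~(2), simulate $\mathcal C$ without using $\fl{out}$, increment an extra counter before each of its steps, and jump to $\fl{fail}$ when $\mathcal C$ terminates. If $\mathcal C$ terminates, the program fails on all large inputs. Otherwise the pool always runs out, and the output is $0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:compress}]
Compose the reduction from 3SAT with the algorithm for a sufficiently small $\delta$. This decides all sufficiently long instances of 3SAT in polynomial time, using queries to 3SAT of length at most $\sqrt\ell$. Answer the queries recursively. For some constant $d$, the running time satisfies $t(\ell)\leq\ell^d\,t(\sqrt\ell)$ for large $\ell$, so $t(\ell)=O(\ell^{2d})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:diagonal}]
Enumerate the oracle machines and put $\ell_0=2$. Let $\ell_i$ be the least integer greater than $\ell_{i-1}$ with the following property: for each of the first $i$ machines there is an instance of 3SAT, of some length $\ell$ with $\ell_{i-1}\leq\ell<\ell_i$, that the machine with oracle $L$ does not answer correctly within $\ell^{i^2}$ steps. This integer exists because $\mathrm{3SAT}\notin\mathrm P^L$, and it is computable because $L$ is decidable.

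Put $g(1)=1$, and $g(\ell)=i$ for $\ell_{i-1}\leq\ell<\ell_i$. Then $g$ is a rate. Suppose that the $e$th machine decides 3SAT within $\ell^{d\,g(\ell)}$ steps for all $\ell\geq2$. For $i\geq\max(d,e)$, it then answers all instances with $\ell_{i-1}\leq\ell<\ell_i$ correctly within $\ell^{i^2}$ steps. This contradicts the choice of $\ell_i$.
\end{proof}

\end{document}
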